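# The sharp Read–Shockley law in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Lauteri–Luckhaus model of a nonlinearly elastic crystal with dislocations in three dimensions, with no assumption on the geometry of the defects. We prove that it Γ-converges to a grain boundary energy on polycrystals. We determine the exact leading term of this energy at small angles, for every lattice, elasticity tensor, rotation axis and boundary normal.

## 1. Introduction

### The model

Let $\Lambda\subset\mathbb R^3$ be a lattice. Let $W$ be continuous on $\mathbb R^{3\times3}$ and $C^2$ near $SO(3)$, with
$$W(AR)=W(A)\quad (R\in SO(3)),\qquad c\operatorname{dist}^2(A,SO(3))\le W(A)\le C\operatorname{dist}^2(A,SO(3)).$$
The form $Q(\beta)=\frac12D^2W(I)[\beta,\beta]$ depends only on $\operatorname{sym}\beta$ and is positive definite on symmetric matrices. Curl and divergence act on rows.

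An *$\varepsilon$-configuration* in $\Omega\subset\mathbb R^3$ consists of a closed set $S\subset\mathbb R^3$ and a curl-free field $A\in L^2_{\rm loc}(\Omega\setminus S;\mathbb R^{3\times3})$ whose circulations lie in $\varepsilon\Lambda$. Equivalently, $A=\nabla v$, where $v:\Omega\setminus S\to\mathbb R^3/\varepsilon\Lambda$ has local $H^1$ lifts. The *core* $S^\varepsilon$ is the open $\varepsilon$-neighbourhood of $S$. The energy is
$$F_\varepsilon(A,S;U)=\frac1\varepsilon\Big(\int_{U\setminus S^\varepsilon}W(A)\,dx+|U\cap S^\varepsilon|\Big).$$
Other core radii and weights reduce to this case by rescaling. The energy does not see $A$ in the core, so **we reset $A=I$ there**.

A *microrotation* is a map $R\in BV(\Omega;SO(3))$ whose derivative has only a jump part. Define
$$\Phi(R^-,R^+,n)=\inf\ \liminf_j F_{\varepsilon_j}(A_j,S_j;V).\tag{1}$$
The infimum is over unit cubes $V$ centred at $0$ with a face normal to $n$, sequences $\varepsilon_j\to0$, and configurations converging in $L^1(V)$ to the map equal to $R^\pm$ on $\{\pm x\cdot n>0\}$. Rotating the body gives
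$$\Phi(R^-O,R^+O,O^Tn)=\Phi(R^-,R^+,n),\qquad O\in SO(3).\tag{2}$$

### Previous results

Read and Shockley [RS] computed the energy $E_0\vartheta|\log\vartheta|+O(\vartheta)$ of a prescribed array of straight dislocations forming a boundary of angle $\vartheta$.

In two dimensions, Lauteri and Luckhaus [LL] proved the scaling $\vartheta|\log\vartheta|$ without any ansatz, together with the emergence of microrotations. They left the three-dimensional case open. Fortuna, Garroni and Spadaro [FGS] proved Γ-convergence in two dimensions, with upper and lower bounds that differ by a constant factor. The subsequent works [ST, CS] are also planar.

Grabner and Theil [GT] obtained the exact constant for identical edge dislocations in planar, linear, isotropic elasticity. They point out that matching constants are not known for the Lauteri–Luckhaus model.

In three dimensions, derivations of the logarithmic energy of dislocations assume that the lines are dilute [CGO, GMS] or lie in one slip plane [CGM].

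### New results

**Theorem 1.** Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz domain.

(a) If $\varepsilon_j\to0$ and $F_{\varepsilon_j}(A_j,S_j;\Omega)$ is bounded, then a subsequence of $A_j$ converges in $L^2(\Omega)$ to a microrotation.

(b) With respect to $L^1$ convergence of $A$, the energies $F_\varepsilon$ Γ-converge to $\int_{J_R}\Phi(R^-,R^+,n_R)\,d\mathcal H^2$ on microrotations, and to $+\infty$ otherwise. The density $\Phi$ is continuous and comparable to $\varpi(|R^+-R^-|)$, where $\varpi(\theta)=\theta\log(2+1/\theta)$.

The classical prelogarithmic energy of a straight dislocation with Burgers vector $b$ and direction $t\in S^2$ is
$$\psi(b,t)=\frac1{4\pi^2}\int_{S^2\cap t^\perp}\ \min_{a\in\mathbb R^3}Q\big(b\otimes(t\times\xi)+a\otimes\xi\big)\,d\mathcal H^1(\xi).\tag{3}$$
As in [FG], let
$$g(\alpha)=\inf\Big\{\sum_ic_i\psi(b_i,t_i):\ \alpha=\sum_ic_i\,b_i\otimes t_i,\ c_i\ge0,\ b_i\in\Lambda,\ t_i\in S^2\Big\},$$
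where the sums are finite. Since $\psi(b,t)$ is comparable to $|b|^2$, the function $g$ is a norm on $\mathbb R^{3\times3}$.

The two-valued map in (1) has curl $\alpha\,\mathcal H^2|_{n^\perp}$, where $\alpha$ is the Frank–Bilby tensor
$$\alpha x=(R^+-R^-)(x\times n).$$
The matrix $R^+-R^-$ has singular values of the form $\sigma,\sigma,0$, so $|\alpha|$ is comparable to $|R^+-R^-|$. By (2) it suffices to consider $R^-=I$.

**Theorem 2.** As $\theta=|R-I|\to0$, uniformly in $n$ and in the rotation axis,
$$\boxed{\ \Phi(I,R,n)=(1+o(1))\,g(\alpha)\,|\log\theta|.\ }$$

**Corollary 3.** Let $\Lambda=a\mathbb Z^3$, and let $Q$ be isotropic with shear modulus $G$ and Poisson ratio $\nu\in[0,\frac12)$. Let $R$ be the rotation by $\vartheta$ about $e_3$. As $\vartheta\downarrow0$,
$$\frac{\Phi(I,R,n)}{\vartheta|\log\vartheta|}\to\begin{cases}\dfrac{Ga\,(|n_1|+|n_2|)}{4\pi(1-\nu)}&\text{if }n\perp e_3\text{ (tilt)},\\[2mm] \dfrac{Ga}{2\pi}&\text{if }n=e_3\text{ (twist)}.\end{cases}$$
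For the planar model of [FGS], with $W=\operatorname{dist}^2(\cdot,SO(2))$ and lattice $a\mathbb Z^2$, the corresponding limit is $a(|n_1|+|n_2|)/4\pi$.

The tilt coefficient is the one computed by Read and Shockley. It is therefore optimal among all three-dimensional defect configurations. We do not identify the term of order $\vartheta$.

### Method

The planar proof in [LL] uses a ball construction. We replace it by three steps.

1. The power $4/5$ of the coarse-grained dislocation density is summable over all locations and scales (§3).
2. At most scales, the macroscopic Burgers flux is carried by cubes of bounded multiplicity (§4).
3. On these cubes, each scale costs the full line tension (§5).

The upper bound is in §6, and Γ-convergence is in §7.

## 2. Preliminaries

Unless stated otherwise, we use lattice units, $\varepsilon=1$. Write $\mathcal E(U)=F_1(A,S;U)$ and $\mu=\operatorname{curl}A$. Fix
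$$p=4/5,\qquad q=6/5.$$
Sums over scales run over powers of two.

Let $\zeta^s$ be the uniform probability density on $[-s,s]^3$. The infinite convolution $\eta^s=\zeta^{s/2}*\zeta^{s/4}*\cdots$ is smooth and supported in $[-s,s]^3$. Put $f_s=f*\eta^s$, so that $f_{2s}=\zeta^s*f_s$.

A three-tensor that is skew in its first two indices and symmetric in its last two vanishes. Hence there are linear maps $L(B),L'(B)$, depending smoothly on a matrix $B$ near $SO(3)$, such that every smooth matrix field $H$ satisfies
$$\nabla H=L(B)\operatorname{curl}H+L'(B)\nabla\operatorname{sym}(HB^T).\tag{4}$$
Here $B$ is constant. We extend $L,L'$ to smooth compactly supported functions of $B$.

We need a mixed-growth version of the rigidity estimates in [MSZ, CG].

**Lemma 4.** Let $K$ be a cube of side $s\ge1$ whose $5$-neighbourhood has energy at most $ms$. Then $A=R+f+f'$ on $K$, where $R\in SO(3)$ and
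$$\Big(s^{-3}\int_K|f|^q\Big)^{1/q}\le C\frac ms,\qquad s^{-3}\int_K|f'|^2\le C\frac m{s^2}.$$

*Proof.* Put $d=\operatorname{dist}(A_1,SO(3))$. We claim that
$$\int_{B_1(x)}|A-A_1|^2+|\nabla A_1(x)|^2+d(x)^2+|\mu_1(x)|\le C\mathcal E(B_5(x)).$$
If $B_3(x)$ misses the core, then $\mu_1(x)=0$. The other terms are controlled by the estimate $\min_R\|\nabla v-R\|_2\le C\|\operatorname{dist}(\nabla v,SO(3))\|_2$ of [FJM] on $B_3(x)$. Otherwise $\mathcal E(B_5(x))\ge|B_1|$ and $\int_{B_3(x)}|A|^2\le C\mathcal E(B_5(x))$, which also gives the claim.

Apply (4) pointwise with $H=A_1$ and $B=A_1(x)$. This gives
$$\nabla A_1=L(A_1)\mu_1+\tfrac12L'(A_1)\nabla(A_1A_1^T-I)+O(d|\nabla A_1|).$$
By the product rule,
$$\nabla A_1=T+\operatorname{div}T',\qquad |T(x)|+|T'(x)|^2\le C\mathcal E(B_5(x)).\tag{5}$$

Rescale $K$ to a unit cube. The Bogovskii operator is a right inverse of the divergence on functions of mean zero, and it is bounded from $L^r$ to $W_0^{1,r}$ for all $1<r<\infty$ [Ga, III.3]. Test (5) with its values, using $r=2$ and $r=6$, and recall that $W^{1,6}_0\subset L^\infty$. By duality, $A_1$ minus its mean is the sum of an $L^q$ function of norm at most $C\|T\|_1$ and an $L^2$ function of norm at most $C\|T'\|_2$.

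Scale back and add $A-A_1$ to the second function. The mean lies within $C(m+\sqrt m)/s$ of a rotation. Put the difference into $f$ if $m\ge1$, and into $f'$ otherwise. ∎

**The strain.** Let $U$ be a bounded open set and fix $\delta_0\in(0,1)$. Put $e=\sqrt{AA^T}-I$ at points of $U$ where $\operatorname{dist}(A,SO(3))\le r_0$, and $e=0$ elsewhere. Choose $r_0$ so small that
$$\int Q(e)\le(1+\delta_0)\mathcal E(U).\tag{6}$$
Constants may depend on $W,\Lambda,\delta_0$. Taylor expansion gives, for every rotation $R$,
$$|\operatorname{sym}(AR^T)-I-e|\le C\min(|A-R|^2,|A-R|)\quad\text{in }U.$$
Define
$$E_s=\int|\hat e(\xi)|^2\frac{|s\xi|^2}{(1+|s\xi|^2)^2}\,d\xi,\qquad\text{so that}\quad\sum_sE_s\le C\mathcal E(U).$$

**Cubes.** Let $\mathcal D$ consist of the dyadic cubes $P$ of side $s=s_P\ge1$ whose concentric dilate $40P$ lies in $U$. Put
$$m_P=\mathcal E(20P)/s,\qquad z_P=m_Ps^{-1/10}.$$
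Call $P$ *light* if $m_P\le\sqrt s$, and *heavy* otherwise. Let $R_P$ be the rotation given by Lemma 4 on $9P$.

With $x_P$ the centre of $P$, rescale $P$ to $P_0=(-\frac12,\frac12)^3$ by
$$\tilde A(y)=s(A(x_P+sy)-R_P),\qquad\tilde e(y)=s\,e(x_P+sy),\qquad\tilde\mu=\operatorname{curl}\tilde A.$$
This preserves circulations. Let $\omega_P=\min_c\|\tilde e-c\|_{H^{-1}(9P_0)}$, where $c$ ranges over constants.

Split $\tilde e=(\tilde e-\tilde e_1)+\tilde e_1$ and apply Poincaré's inequality to the second term. Bounded overlap and Plancherel's theorem give $\sum_{s_P=s}s\,\omega_P^2\le CE_s$. Thus
$$\sum_{P\in\mathcal D}s_P(\omega_P^2+z_P)\le C\mathcal E(U).\tag{7}$$
For light cubes, Lemma 4 and the Taylor estimate give
$$\|\operatorname{sym}(\tilde AR_P^T)-\tilde e\|_{L^1(9P_0)}\le Cs\big((m_P/s)^q+m_P/s^2\big)\le Cz_P.\tag{8}$$
Together with (4), this yields
$$|\nabla\tilde A_u|\le C|\tilde\mu_u|+C_u(\omega_P+z_P)\quad\text{on }7P_0,\qquad 0<u\le1.\tag{9}$$

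## 3. Summability over all scales

For $P\in\mathcal D$ of side $s$, define
$$k_P=s^2\sup_P|\mu_s|,\qquad d_P=s^2\sup_P|\nabla A_s|,\qquad K_P^p=\sum_{P'}\Big(\frac{s_{P'}}s\Big)^{11/10}k_{P'}^p.$$
The last sum runs over dyadic cubes $P'\subset9P$ with $1\le s_{P'}\le s/2$. These all belong to $\mathcal D$. The number $k_P$ measures the net Burgers vector through $P$.

**Proposition 5.**
$$\sum_{P\in\mathcal D}s_P\big(k_P^p+K_P^p+\min(d_P^2,d_P^p)\big)\le C\mathcal E(U).$$

*Proof.* Take $P$ of side $s\ge4$ and rescale it. For dyadic $u\in[1/s,1/2]$,
$$\sum_{s_{P'}=us}k_{P'}^p\le u^{-11/10}K_P^p.\tag{10}$$
Let $\mu_u^*(x)$ be the supremum of $|\tilde\mu_u|$ on $x+[-u,u]^3$. Since $\ell^p\subset\ell^q$,
$$\|u\mu_u^*\|_{L^q(7P_0)}\le Cu^{3/q-1}\Big(\sum_{s_{P'}=us}k_{P'}^p\Big)^{1/p}\le Cu^{1/8}K_P.\tag{11}$$

*Step 1: quantization.* Since $\operatorname{div}\tilde\mu=0$, we have $\tilde\mu_u-\tilde\mu_{2u}=\operatorname{curl}\beta^u$ and $\tilde\mu_{1/2}=\operatorname{curl}\beta'$, where, row by row,
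$$\beta^u(x)=\int\zeta^u(y)\int_0^1\tilde\mu_u(x-\tau y)\times y\,d\tau\,dy,\qquad\beta'(x)=\int_0^1\tau\tilde\mu_{1/2}(\tau x)\times x\,d\tau.$$
By (11),
$$\beta=\beta'+\sum_{1/s\le u\le1/4}\beta^u\quad\text{satisfies}\quad\operatorname{curl}\beta=\tilde\mu_{1/s},\qquad\|\beta\|_{L^q(7P_0)}\le CK_P.\tag{12}$$

For $y\in3P_0$, let $f^i(y)$ be the circulation of $\beta$ around the unit coordinate square with centre $y$ and normal $e_i$. Then $\|f^i\|_q\le CK_P$. By Stokes' theorem, $f^i(y)$ is also the circulation of $A_1$ around the unscaled square. It lies in $\Lambda$ unless that loop passes within distance $3$ of $S$.

Let $j_P$ be the number of unit dyadic cubes meeting $S\cap7P$. Then $j_P\le Csm_P$, and the exceptional $y$ have measure at most $Cj_P/s^2$. On $\Lambda$ we have $|b|\le C|b|^q$, and everywhere $|b|\le|b|^q+1$. Moreover, $\tilde\mu_1e_i$ is the convolution of $f^i$ with a bounded kernel supported in $[-1,1]^3$. Therefore
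$$k_P\le C\sum_i\|f^i\|_1\le CK_P^q+Cj_P/s^2.$$
Since $j_P$ is an integer, $j_P^p\le j_P$. Hence
$$k_P^p\le CK_P^{pq}+Cz_P.\tag{13}$$

*Step 2: rigidity.* Let $P$ be light, fix a dyadic $u\in[1/s,1/4]$, and set
$$D(x)=\tilde A_u(x+e_i/2)-\tilde A_u(x-e_i/2),\qquad x\in3P_0.$$
Integrate (9) along the segment joining these two points. Using $(\sum a_j)^p\le\sum a_j^p$ and (10), we get
$$\int|D|^p\le Cu^{2-p}\sum_{s_{P'}=us}k_{P'}^p+C_u(\omega_P+z_P)^p\le Cu^{1/10}K_P^p+C_u(\omega_P+z_P)^p.$$

Next write $\tilde A_u=\tilde A_{1/2}+\sum_{u\le r\le1/4}(\tilde A_r-\tilde A_{2r})$. By (9) and (11),
$$\|D\|_q\le CK_P+C_u(\omega_P+z_P).$$
Hölder's inequality gives $\|D\|_1\le\|D\|_p^{2/5}\|D\|_q^{3/5}$. Also, $\partial_i\tilde A_1$ is the convolution of $D$ with a bounded kernel supported in $[-1,1]^3$. Thus
$$k_P\le Cu^{1/20}K_P+C_u(\omega_P+z_P).\tag{14}$$

*Step 3: absorption.* We claim that for every $\delta>0$ and every $P\in\mathcal D$,
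$$k_P^p\le\delta K_P^p+C_\delta(\omega_P^2+z_P).\tag{15}$$
Choose $u=u(\delta)$ small. There are three cases.

- Suppose $P$ is light and $s\ge1/u$. If $K_P\le c_\delta$ for a small constant $c_\delta$, use (13). Otherwise use (14) and Young's inequality, in the form $C_u(\omega_P+z_P)^p\le\frac\delta2c_\delta^p+C_\delta(\omega_P^2+z_P)$.
- Suppose $P$ is heavy. Lemma 4 gives $k_P\le Cd_P\le C(m_P+\sqrt{m_P})$ for every cube. Here this implies $d_P^p\le Cm_P^p\le Cz_P$.
- Suppose $s<1/u$. Either $k_P=0$, or $3P$ meets the core. In the latter case $m_P\ge cu$, so $k_P^p\le C_\delta z_P$.

This proves (15). Exchanging the order of summation gives $\sum s_PK_P^p\le C\sum s_Pk_P^p$. All sums are finite. Multiply (15) by $s_P$, sum, choose $\delta$ small and use (7). This bounds the first two terms of the proposition.

For the third term, heavy cubes have already been treated. On light cubes, (9) with $u=1$ gives $\min(d_P^2,d_P^p)\le C(k_P^p+\omega_P^2+z_P)$. ∎

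## 4. The Burgers flux and compactness

Proposition 5 controls $\sum s_Pk_P$ only over cubes where $k_P$ is bounded. We now show that the other cubes can be discarded. The argument truncates in the target and uses the chain rule, in the spirit of [AM].

Let $V$ be an open unit cube of any orientation, and let $\phi\in C_c^\infty(V;\mathbb R^{3\times3})$ satisfy $|\phi|\le1$. Put $U=\ell V$ and $\bar\phi=\phi(\cdot/\ell)$. Let $U'$ be $U$ without a boundary layer of width $5$. Suppose that
$$\mathcal E(U)\le E,\qquad\int_{U'}|A-R|^q\le\ell^3\theta^q$$
for some rotation $R$ and some $\theta>0$.

Let $\ell_1$ be the largest power of two below $c_\phi\ell$. We choose $c_\phi\le1/\|\nabla\phi\|_\infty$ so small that the $100\ell_1$-neighbourhood of $\operatorname{supp}\bar\phi$ lies in $U$. The constants $c_\phi,C_\phi$ depend only on $\|\phi\|_{C^2}$ and on $\operatorname{dist}(\operatorname{supp}\phi,\partial V)$.

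Let $M\ge3$, and let $\mathcal I$ be a set of dyadic scales in $[M^2,\ell_1]$. For each $s\in\mathcal I$, discard some cubes of $\mathcal D$ of side $s$, including all heavy ones. Let $N_s$ be $s$ times the number discarded, and assume
$$\sum_{s\in\mathcal I}N_s\le CM^{-p}E.\tag{16}$$
The heavy cubes alone satisfy (16), since they contribute at most $CE/\sqrt s$ to $N_s$. Let $G_s$ be the union of the remaining cubes of side $s$ on which $\inf|A_s-R|\le\sqrt M/s$.

**Proposition 6.** There are weights $w^s$ with $0\le w^s\le1_{G_s}$ on $\operatorname{supp}\bar\phi$ such that
$$\sum_{s\in\mathcal I}\Big|\langle\mu,\bar\phi\rangle-\int w^s\bar\phi:\mu_s\Big|\le\frac C{\log M}\sum_{s\in\mathcal I}\int_{G_s}|\mu_s|+CM^{-1/10}E+C_\phi\sum_{s\in\mathcal I}\rho(s),$$
where
$$\rho(s)=\ell^2\theta(s\theta)^{1/5}+\ell s\theta+\sqrt{s\theta E\ell\log\ell}.$$

*Proof.* Let $\chi$ be a cutoff with $|\nabla\chi|\le C/s$ that vanishes on the discarded cubes of side $s$ and equals $1$ at distance at least $s$ from them. Fix a smooth function $H:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put
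$$h(B)=H\Big(\frac{\log(s|B-R|)}{\log M}\Big),\qquad w^s=\chi\,h(A_s).$$

*Step 1: truncation.* In $\langle\mu,\bar\phi\rangle=\int(A-R):\operatorname{curl}\bar\phi$, make three successive changes.

- Replace $A$ by $A_s$. Moving the convolution onto the test function, the error is at most $C_\phi\ell s\theta$.
- Insert $h(A_s)$. Since $h=1$ where $|A_s-R|\le1/s$, the error is at most $C_\phi\ell^2\theta^qs^{q-1}$.
- Insert $\chi$. The error is at most $C\sqrt MN_s$.

Now integrate by parts. The term containing $\nabla\chi$ is again at most $C\sqrt MN_s$. The chain rule gives
$$\operatorname{curl}\big(h(A_s)(A_s-R)\big)=h(A_s)\mu_s+Y(A_s)\nabla A_s.$$
Here $|Y|\le C/\log M$ and $\operatorname{Lip}Y\le CsM^{-1/4}$. The function $Y$ is supported where $M^{1/4}\le s|B-R|\le M^{1/2}$. By (16), it remains to estimate $\int\bar\phi:\chi Y(A_s)\nabla A_s$.

On a light cube $P$ of side $s$, we have $|A_s-R_P|\le C(m_P+\sqrt{m_P})/s$ and $|\nabla e_s|\le C\sqrt{m_P}/s^2$. Thus (4) and (8) give
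$$\nabla A_s=L'(A_s)\nabla e_s+O(|\mu_s|+z_P/s^2)\quad\text{on }P.$$
The term $|\mu_s|$ produces the first error in the proposition. The terms $z_P$ contribute at most $CE\sum_{s\ge M^2}s^{-1/10}\le CM^{-1/5}E$. We are left with
$$\int\bar\phi:Z\nabla e_s,\qquad Z=\chi\,Y(A_s)L'(A_s).$$

*Step 2: almost orthogonality.* Split frequency space into $\{|\xi|\ge1/s\}$, dyadic annuli, and $\{|\xi|<1/\ell_1\}$. For $f=\bar\phi Z$, Plancherel's theorem gives
$$\Big|\int f\,\nabla e_s\Big|\le C\sum_{s\le r\le\ell_1}\frac{\sqrt{E_r}}r\sup_{|y|\le r}\|f(\cdot+y)-f\|_2+\frac{C\sqrt E}{\ell_1}\|f\|_2.\tag{17}$$
By Chebyshev's inequality, $\int|Z|^2\le C\ell^3s\theta$ on the $\ell_1$-neighbourhood of $\operatorname{supp}\bar\phi$. Hence the last term of (17) and the increments of $\bar\phi$ together contribute at most $C_\phi\sqrt{s\theta E\ell\log\ell}$.

To treat the increments of $Z$, let $d_u^*(x)$ be the largest $d_P$ among cubes of side $u$ within distance $2u$ of $x$. Telescoping gives, for $|y|\le r$,
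$$|A_s(x+y)-A_s(x)|\le C\sum_{s\le u\le r}\frac{d_u^*(x)+d_u^*(x+y)}u.$$
For $\lambda\le1$ we have $\min(1,\lambda d)^2\le\lambda^p\min(d^2,d^p)$. Apply this with $\lambda=M^{-1/4}s/u$, and put $D_u=\sum_{s_P=u}u\min(d_P^2,d_P^p)$. We obtain
$$\|Z(\cdot+y)-Z\|_{L^2(\operatorname{supp}\bar\phi)}\le Cs\sqrt{N_s}+CM^{-1/10}\sum_{s\le u\le r}(s/u)^{2/5}u\sqrt{D_u}.$$
After summation over $s$, the contribution to (17) is at most
$$C\sum_{s\le r}\frac sr\sqrt{N_sE_r}+CM^{-1/10}\sum_{s\le u\le r}\Big(\frac su\Big)^{2/5}\frac ur\sqrt{D_uE_r}.$$
This is at most $CM^{-1/10}E$, by Cauchy–Schwarz, (16) and Proposition 5. ∎

**Corollary 7.** For each $\phi$ as above there is $\tau_\phi>0$ with the following property. If $\tau\le\tau_\phi$, $\ell\ge1/\tau$ and $\mathcal E(\ell V)\le\tau\ell^2$, then
$$|\langle\mu,\bar\phi\rangle|\le C\frac{\tau\ell^2}{|\log\tau|}.$$
The constant $C$ does not depend on $\phi$.

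*Proof.* Take $E=\tau\ell^2$. Lemma 4 on $U'$ allows $\theta=C\tau$. Take $M=3$, let $\mathcal I$ consist of the dyadic scales in $[9,\tau^{-1/2}]$, and discard the heavy cubes and those with $k_P>1$.

Proposition 5 gives (16) and $\sum_s\int_{G_s}|\mu_s|\le CE$. Since $(\log\ell)/\ell\le\tau|\log\tau|$, we also have $\sum_s\rho(s)\le C\tau^{1/10}E$. For small $\tau$, Proposition 6 therefore gives $\#\mathcal I\,|\langle\mu,\bar\phi\rangle|\le CE$. ∎

**Proof of Theorem 1(a).** Return to the original units. Apply Lemma 4 on a grid of fixed mesh $r$. On compact subsets of $\Omega$, the field $A_j$ lies within $Cr+o(1)$ in $L^1$ of a rotation field that is constant on grid cubes. Also $\operatorname{dist}(A_j,SO(3))\to0$ in $L^2(\Omega)$. Hence a subsequence converges in $L^2(\Omega)$ to a rotation field $R$.

We may assume that the energy measures converge weakly* to a measure $\lambda$. After rescaling, the field $T'$ in (5) tends to zero in $L^2_{\rm loc}$. Therefore
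$$|DR|\le C\lambda.\tag{18}$$

Write $\operatorname{curl}R=k\lambda$, and let $V_r(x)$ be the closed cube of side $r$ centred at $x$. For $\lambda$-almost every $x$, the point $x$ is a Lebesgue point of $k$, and $\lambda(V_r(x))\le16\lambda(V_{r/2}(x))$ along a sequence $r\to0$.

Suppose that also $\lambda(V_r(x))/r^2\to0$, and that $k(x)\ne0$. Apply Corollary 7 on these cubes, with $\tau=2\lambda(V_r(x))/r^2$. As test function use $k(x)/|k(x)|$ times a cutoff equal to $1$ on the half cube. Letting $j\to\infty$ and then $r\to0$ gives $k(x)=0$, a contradiction.

Thus $\operatorname{curl}R$ is concentrated where $\lambda$ has positive upper $2$-density. That set is $\sigma$-finite for $\mathcal H^2$, so the diffuse part $\tilde DR$ of $DR$ vanishes on it [AFP]. Hence $\operatorname{curl}R$ has no diffuse part. The chain rule applied to $RR^T=I$ gives $\operatorname{sym}((\tilde D_iR)R^T)=0$. The algebraic identity (4) now gives $\tilde DR=0$. ∎

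## 5. The sharp lower bound

Let $\mathsf B(\xi)=b\otimes(t\times\xi)+a(\xi)\otimes\xi$ be the minimizing matrix in (3). It is smooth and odd in $\xi$, and $DQ(\mathsf B(\xi))\xi=0$.

Define $\beta_{b,t}$ on $t^\perp$ by $\hat\beta_{b,t}(\xi)=-i|\xi|^{-1}\mathsf B(\xi/|\xi|)$, and extend it constantly along $t$. It is real, homogeneous of degree $-1$, and smooth off $\mathbb Rt$. Its curl is $b\otimes t\,\mathcal H^1|_{\mathbb Rt}$.

Fix a real radial function $\kappa\in C_c^\infty(B_1)$ with $\int\kappa=0$ and $\int_0^\infty\hat\kappa(u\xi)^2\,du/u=1$ for $\xi\ne0$. Put $\kappa^u=u^{-3}\kappa(\cdot/u)$. Then
$$\int_0^\infty\!\!\int Q(\kappa^u*e)\,dx\,\frac{du}u=\int Q(e),\qquad\int_{t^\perp}Q(\kappa*\beta_{b,t})=\psi(b,t)=\int_{S^2\cap t^\perp}Q(\beta_{b,t}).\tag{19}$$
The first two identities follow from Plancherel's theorem. The last holds because the planar Fourier transform maps $r^{-1}e^{ik\vartheta}$ to $2\pi(-i)^{|k|}r^{-1}e^{ik\vartheta}$.

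Call a distribution $\mu$ and a symmetric matrix distribution $e$ *compatible* if $\langle e,\operatorname{curl}\Sigma\rangle=\langle\mu,\Sigma\rangle$ for every test field $\Sigma$ with symmetric curl.

**Lemma 8.** Let $\mu=b\otimes t\,\mathcal H^1|_\gamma$ be a finite measure in an open set, where $\gamma$ is countably rectifiable with tangent $t$. Let $e$ be compatible with $\mu$. For every continuous $\varphi\ge0$ of compact support,
$$\liminf_{u\to0}\int\varphi\,Q(\kappa^u*e)\ge\int_\gamma\varphi\,\psi(b,t)\,d\mathcal H^1.$$

*Proof.* First fix $b,t$ and $\delta>0$. Let $Q^*$ be the Legendre transform of $Q$ on symmetric matrices. The stress $\sigma_0=DQ(\kappa*\beta_{b,t})\in L^2(t^\perp)$ is symmetric, satisfies $\hat\sigma_0\xi=0$, and obeys
$$\int_{t^\perp}\sigma_0:(\kappa*\beta_{b,t})-Q^*(\sigma_0)=\psi(b,t).$$
If $J$ is the matrix of $\xi\times$, then $\hat\sigma_0=J(|\xi|^{-4}J^T\hat\sigma_0J)J^T$. Approximating first in frequency and then cutting off in space, we see that $\sigma_0$ is an $L^2(t^\perp)$ limit of fields $\operatorname{curl}(\operatorname{curl}\chi)^T$, with $\chi\in C_c^\infty(t^\perp)$ symmetric.

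Fix a good approximation, and cut $\chi$ off in the direction $t$ near $\pm N$. The end effects are bounded independently of $N$. For all large $N$ we obtain $\Sigma\in C_c^\infty(B_N)$ with symmetric curl such that
$$\int_{\mathbb Rt}(b\otimes t):(\kappa*\Sigma)\,d\mathcal H^1-\int Q^*(\operatorname{curl}\Sigma)\ge2N(\psi(b,t)-\delta).$$

At almost every $x\in\gamma$, the blow-ups of $\mu$ converge to the straight dislocation with data $b(x),t(x)$. Compatibility and the inequality $Q(\beta)\ge\sigma:\beta-Q^*(\sigma)$ give
$$\liminf_{N\to\infty}\ \liminf_{u\to0}\ \frac1{2Nu}\int_{B_{Nu}(x)}Q(\kappa^u*e)\ge\psi(b(x),t(x)).$$
Let $\gamma'\subset\gamma$ be a finite disjoint union of compact subsets of embedded $C^1$ arcs. Then $\mathcal H^1(\gamma'\cap B_r(y))\le(2+o(1))r$ as $r\to0$, uniformly in $y$. Multiply the last inequality by $\varphi$, integrate over $\gamma'$, and use Fatou's lemma and Fubini's theorem. Finally, exhaust $\gamma$ by such sets $\gamma'$. ∎

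The convergence in Lemma 8 is not uniform in $\mu$. Averaging over scales makes it uniform.

**Lemma 9.** Given $M,\delta>0$, there are $s_0$ and finitely many weights $c_j\ge0$, $j\ge1$, with sum $1$, such that the following holds. Suppose that $P\in\mathcal D$ has side $s\ge s_0$ and
$$K_P\le M,\qquad\omega_P\le M,\qquad m_P\le M\log s,\qquad\inf_P|A_s-I|\le\sqrt M/s.\tag{20}$$
Then
$$\log2\int_Pg(\mu_s)\le\sum_jc_j\int_{2^{-j-1}s}^{2^{-j}s}\!\int(1_P*\eta^s)\,Q(\kappa^u*e)\,dx\,\frac{du}u+\delta s.$$

*Proof.* Let $X$ be the set of compatible pairs $(\mu,e)$ on $5P_0$ for which $\|e\|_{H^{-1}}\le M$ and $\mu$ is a divergence-free rectifiable measure with multiplicities in $\Lambda$ and mass at most $C_1M$. The constant $C_1$ is fixed below.

The Federer–Fleming closure theorem [FF] states that weak limits of integer rectifiable cycles of locally bounded mass are integer rectifiable. Applied in a basis of $\Lambda$, it shows that $X$ is compact and metrizable in the weak topology.

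*Step 1: limits lie in $X$.* Take any sequence of configurations and cubes satisfying (20), with $s\to\infty$. These cubes are eventually light. Lemma 4 gives
$$\|\tilde A\|_{L^1(9P_0)}=O(\log s),\qquad|R_P-I|=O(s^{-1}\log s).$$
In particular, $\tilde\mu-\tilde\mu_{1/s}\to0$ in distributions. By (12), a subsequence of $\tilde\mu$ converges on $7P_0$ to a distribution $\mu$. After subtracting constants, $\tilde e$ converges weakly in $H^{-1}$ to some $e$.

By (8), $\operatorname{sym}\tilde A-\tilde e\to0$ in $L^1$, so the limits are compatible. Corollary 7 on $9P$, with $\tau=M\log s/s$, shows that $\mu$ is a measure of mass at most $C_1M$, for a fixed constant $C_1$.

It remains to prove integrality. Each term of the sum (12) converges uniformly on $5P_0$, and (11) controls the tails. Hence the potentials converge *strongly* in $L^q(5P_0)$ to a field $\beta$ with curl $\mu$. As in §3, their circulations around translates of a fixed square lie in $\Lambda$, except for a set of translations of measure $O(m_P/s)\to0$. The circulations of $\beta$ therefore lie in $\Lambda$ for almost every translate.

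Take a randomly translated cubic grid of mesh $h$. Give each dual edge the multiplicity equal to the circulation of $\beta$ around the face it crosses. Away from the boundary, this defines a polygonal cycle with multiplicities in $\Lambda$. Its expected mass is at most $3|\mu|(5P_0)$.

By discrete summation by parts, the action of this cycle on a test field $\Sigma$ is a Riemann sum for $\int\beta:\operatorname{curl}\Sigma$. These sums converge in mean as $h\to0$, as one sees by approximating $\beta$ in $L^1$ by continuous fields. We can thus choose translations for which the cycles have bounded mass and converge to $\mu$. The closure theorem gives $(\mu,e)\in X$.

*Step 2: uniformity.* Put $\varphi=1_{P_0}*\eta^1$ and
$$f=\log2\int_{P_0}g(\mu_1),\qquad f_j=\int_{2^{-j-1}}^{2^{-j}}\!\int\varphi\,Q(\kappa^u*e)\,dx\,\frac{du}u.$$
These functions of $(\mu,e)$ are sequentially continuous under distributional convergence. On $X$, Jensen's inequality and Lemma 8 give
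$$f\le\log2\int_\gamma\varphi\,\psi(b,t)\,d\mathcal H^1\le\liminf_jf_j.$$
The functions $(f-f_j)^+$ are thus uniformly bounded and tend to zero pointwise on $X$. Hence they tend to zero weakly in $C(X)$.

By Mazur's lemma, some finite convex combination satisfies $\sum c_j(f-f_j)^+\le\delta/2$ on $X$. By Step 1, $f\le\sum c_jf_j+\delta$ holds for all rescaled cubes satisfying (20) with $s$ large. Scaling back proves the lemma. ∎

**Proof of the lower bound in Theorem 2.** Fix a small $\delta>0$ and $M\ge\delta^{-5}$. Let $\mathcal I$ consist of the dyadic scales in $[\theta^{-\delta},\theta^{-1+\delta}]$. Take $\theta$ so small that $\theta^{-\delta}\ge\max(s_0,M^2)$.

Consider a sequence in (1) whose energies tend to a finite number $F$. In lattice units its domains are $\ell V$, with $\ell\to\infty$, and $E=\mathcal E(\ell V)=(F+o(1))\ell^2$. For large $\ell$ we have $\int|A-I|^q\le\ell^3\theta^q$. We apply Proposition 6 with reference rotation $I$.

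Discard the heavy cubes and those violating one of the first three conditions in (20). The cubes with $m_P>M\log s$ contribute at most
$$C\sum_{s\in\mathcal I}\frac E{M\log s}\le\frac{CE}{M\delta}\le CM^{-p}E$$
to $\sum N_s$. Together with (7) and Proposition 5, this proves (16).

All cubes in $G_s$ satisfy (20). If $k_P\le\sqrt\delta$, then $\int_Pg(\mu_s)\le C\delta^{1/10}sk_P^p$. Otherwise apply Lemma 9 and note that $\delta s\le\delta^{1/10}sk_P^p$. At each scale, $\sum_P1_P*\eta^s\le1$. So (6), (19) and Proposition 5 give
$$\log2\sum_{s\in\mathcal I}\int_{G_s}g(\mu_s)\le(1+\delta_0+C\delta^{1/10})E.\tag{21}$$

Choose a matrix $\Xi$ with $\Xi:\alpha=g(\alpha)$ and $\Xi:B\le g(B)$ for all $B$. Then $|\Xi|\le C$. Take $\phi=\varphi\,\Xi$, where $0\le\varphi\le1$ is a cutoff in $V$ with $\int_{n^\perp}\varphi\ge1-\delta$. The cutoff can be fixed up to rotation.

Apply Proposition 6 to a fixed multiple of $\phi$, use (21), and let $\ell\to\infty$. The result is
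$$(\#\mathcal I\log2)(1-\delta)\,g(\alpha)\le\Big(1+\delta_0+C\delta^{1/10}+\frac C{\log M}\Big)F+C_\delta\,\theta^{1+\delta/5}.$$
Here $\#\mathcal I\log2=(1-2\delta)|\log\theta|+O(1)$ and $g(\alpha)\ge c\theta$. Take the infimum over sequences. Then let $\theta\to0$, $M\to\infty$, $\delta\to0$ and $\delta_0\to0$, in this order. ∎

## 6. The sharp upper bound

Choose coordinates with $n=e_3$. A *network* is a finite polygonal cycle $\mu^0=b\otimes t\,\mathcal H^1|_\gamma$ in $(\mathbb R^2/\mathbb Z^2)\times\mathbb R$ with multiplicities in $\Lambda$. Put
$$\alpha^0=\int_\gamma b\otimes t,\qquad\Psi=\int_\gamma\psi(b,t).$$
Since $\mu^0$ is a cycle, $\alpha^0n=0$.

**Lemma 10.** If $\bar\alpha n=0$ and $\delta>0$, there are a network and a number $k\ge1$ with $|\alpha^0/k-\bar\alpha|\le\delta$ and $\Psi/k\le g(\bar\alpha)+\delta$.

*Proof.* Take an almost optimal decomposition $\bar\alpha=\sum c_ib_i\otimes t_i$. Split each horizontal $t_i$ into two slightly tilted directions, and replace $(b_i,t_i)$ by $(-b_i,-t_i)$ where necessary. We may then assume $t_i\cdot n>0$. We have $\sum c_i(t_i\cdot n)b_i=0$.

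Join the planes $x_3=0$ and $x_3=H$ by $N_i=\lfloor Nc_i\,t_i\cdot n\rfloor$ segments of direction $t_i$ and multiplicity $b_i$. Add one vertical segment of multiplicity $-\sum N_ib_i$, which is bounded independently of $N$. Choose distinct starting points, so that the segments meet in only finitely many points.

The multiplicities sum to zero. We can therefore close the network within the two planes, at a cost bounded independently of $H$. Take $k=NH$, with first $N$ and then $H$ large. ∎

**Lemma 11.** For each network and each $\delta>0$, there is a periodic field $\beta$ such that
$$\operatorname{curl}\beta=\mu^0-\alpha^0\mathcal H^2|_{n^\perp},\qquad|\beta(x)|\le\frac{Ce^{-|x_3|}}{\operatorname{dist}(x,\gamma)},$$
and, integrating over one period,
$$\limsup_{r\to0}\frac1{|\log r|}\int_{\operatorname{dist}(x,\gamma)>r}Q(\beta)\le\Psi+\delta.$$
Here $C$ depends on the network and on $\delta$.

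*Proof.* The prescribed curl is divergence-free and has integral zero. Convolve it with the Green function of $-\Delta$ on the cylinder, and take the curl. This gives a field with the required curl and pointwise bound.

Near an interior point of a segment, this field differs by a bounded function from the Biot–Savart field of the whole line. The latter differs from $\beta_{b,t}$ by a gradient $\nabla w$, where $|w|\le C(1+|\log d|)$, $|\nabla w|\le C/d$, and $d$ is the distance to the line.

For each segment, add $\nabla(\chi w)$. Here $\chi$ is a cutoff supported away from the other segments and equal to $1$ near the segment, except within distance $\delta'$ of the vertices. The terms $w\otimes\nabla\chi$ lie in $L^2$. By (19), the limit superior is at most $\Psi+C\delta'$, with $C$ independent of $\delta'$. ∎

**Proof of the upper bound in Theorem 2.** It suffices to consider sequences with $\theta\to0$, convergent normals, and $\alpha/\theta\to\bar\alpha$. By (2) we may keep the normal fixed, with both rotations $R^\pm$ tending to $I$.

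Take the network and the field from Lemmas 10 and 11. Dilate them by $L=k/\theta$, replacing $\beta$ by $L^{-1}\beta(\cdot/L)$. The remaining tensor $\alpha'=\alpha-\alpha^0/L$ satisfies $\alpha'n=0$, and $|\alpha'|\le2\delta\theta$ for small $\theta$. With a basis $b_1,b_2,b_3$ of $\Lambda$, write
$$\alpha'=\sum_{i=1}^3L_i^{-1}\,b_i\otimes t_i,\qquad t_i\perp n,\qquad L_i\ge\frac c{\delta\theta},$$
omitting zero terms.

Realize each term by an array of parallel lines in $n^\perp$ with spacing $L_i$. Lemma 11, rotated and dilated, supplies a field for each array. Its squared $L^2$ norm per unit area, outside the core, is at most $CL_i^{-1}\log L_i$. This constant depends only on $W$ and $\Lambda$.

Let $A$ be the two-valued map $R^\pm$ plus these four fields, and let $S$ be the union of the lines. The surface parts of the curl cancel exactly. What remains is a polygonal cycle with multiplicities in $\Lambda$, so $(A,S)$ is a configuration. The fields $A(\cdot/\varepsilon)$ are admissible in (1).

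For fixed $r$, the $r$-neighbourhood of $S$ contributes $O(\theta)$ to the energy per unit area. Outside it, $|A-R^\pm|=O(1/r)$, so we may expand $W$ to second order. Letting $\theta\to0$ and then $r\to\infty$, the triangle inequality gives
$$\limsup\frac{\Phi(R^-,R^+,n)}{\theta|\log\theta|}\le\Big(\sqrt{g(\bar\alpha)+2\delta}+C\sqrt\delta\Big)^2.$$
Let $\delta\to0$. This completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 1(b)

Taking $S=n^\perp$ shows that $\Phi\le C$. By (18), $\Phi\ge c|R^+-R^-|$. Together with Theorem 2, these bounds show that $\Phi$ is comparable to $\varpi(|R^+-R^-|)$.

**Lower bound.** Let $R$ and $\lambda$ be as in the proof of part (a). At $\mathcal H^2$-almost every jump point, the density of $\lambda$ with respect to $\mathcal H^2|_{J_R}$ is $\lim_{r\to0}\lambda(V_r)/r^2$, where the cubes $V_r$ are adapted to the normal. Rescaling and a diagonal argument produce a sequence admissible in (1). So this density is at least $\Phi(R^-,R^+,n_R)$.

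For the upper bound we first fix boundary values.

**Lemma 12.** Given $R^\pm,n$ and $\delta>0$, there is a cube $\ell V$, with $V$ as in (1), with the following property. For all $c^\pm\in\mathbb R^3$ there is a $1$-configuration in $\ell V$ of energy at most $(\Phi+C\delta)\ell^2$ such that $v=R^\pm x+c^\pm$ and $S=n^\perp$ within distance $2$ of the boundary.

*Proof.* Take a $\delta$-optimal sequence in (1) and pass to lattice units, so that $\ell\to\infty$. Then $\int|A-R^\pm|^2=o(\ell^3)$, and the core has volume $O(\ell^2)$.

Fix $r\ge\max(2,1/\delta)$. Consider concentric shells, one cube thick, of a grid of mesh $r$ adapted to $V$. Use those at distance between $\delta\ell$ and $2\delta\ell$ from the boundary. By averaging, there are a shell and numbers $\sigma\to0$ such that all but $o(\ell^2)$ cubes $P$ of the shell have these two properties:

- $3P$ misses the core and the plane $n^\perp$;
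- $\|A-R^\pm\|_{L^2(3P)}\le\sigma$.

For such a cube, lift $v-R^\pm x-c^\pm$ to $w_P\in H^1(3P;\mathbb R^3)$. Choose the lift whose mean lies in $\Pi+z$, where $\Pi$ is a fundamental parallelepiped of $\Lambda$ and $z\in\Pi$. Call $P$ *regular* if this mean has distance at least $\sqrt\sigma$ from $\partial(\Pi+z)$.

By averaging over $z$, we can arrange that all but $o(\ell^2)$ cubes of the shell are regular, uniformly in $c^\pm$. By Poincaré's inequality, the lifts on adjacent regular cubes agree when $\sigma$ is small. They thus define a single function $w$.

Let $\chi$ pass from $1$ to $0$ across the shell, with $|\nabla\chi|\le C/r$. Keep the configuration inside the shell. Use $R^\pm x+c^\pm+\chi w$ on the regular cubes, and put the other closed cubes of the shell into $S$. Outside the shell use $R^\pm x+c^\pm$ and $S=n^\perp$.

Each regular cube costs at most $Cr$. The added energy is therefore at most $C\ell^2/r+C\delta\ell^2+o(\ell^2)$. ∎

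**Polyhedral maps.** Suppose that $R$ takes finitely many values and has a polyhedral jump set whose faces meet $\partial\Omega$ in zero area. Start from $v=R(x)x$, with $S$ the union of the faces.

Cover all but $o(1)$ of the area of the faces by disjoint translates $x_0+\varepsilon\ell V$ of the cubes from Lemma 12. Insert the corresponding configurations, with $c^\pm=R^\pm x_0/\varepsilon$. The resulting fields converge to $R$. Letting $\delta\to0$ proves the upper bound for such $R$.

**Continuity.** Apply this construction to three layers, the middle one being thin. It gives
$$\Phi(R_1,R_3,n)\le\Phi(R_1,R_2,n)+\Phi(R_2,R_3,n).$$
Since $\Phi\le C\varpi$, the density is continuous in the rotations, uniformly in $n$. By (2) it is jointly continuous.

**Finitely valued maps.** By [BCG], every finitely valued $BV$ map on a Lipschitz domain is an $L^1$ limit of polyhedral ones, with convergence of all continuous surface energies. Extending first by reflection and then translating slightly, we may assume that the faces meet $\partial\Omega$ in zero area. Lower semicontinuity of the Γ-limsup gives the upper bound for all finitely valued maps.

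**General microrotations.** Let $R$ have finite limit energy. Partition $\mathbb R^{3\times3}$ by a randomly translated grid of mesh $h$. Choose a rotation in each cell that meets $SO(3)$, and let $R^h$ be the resulting quantization of $R$. Then $|R^h-R|\le Ch$.

By the coarea formula for each matrix entry, almost surely $R^h\in BV$ and its jump set lies in $J_R$ up to a null set. A jump of size $\theta\le h$ survives with probability at most $C\theta/h$. Its expected cost is at most $C(\theta/h)\varpi(h)\le C\varpi(\theta)$. A jump of size $\theta>h$ also costs at most $C\varpi(\theta)$.

By continuity of $\Phi$ and dominated convergence, the expected energy of $R^h$ tends to the energy of $R$. This completes the proof. ∎

## 8. Proof of Corollary 3

For isotropic $Q$, the minimum in (3) equals
$$G\Big(\frac{(b\cdot(t\times\xi))^2}{1-\nu}+\frac{(b\cdot t)^2}2\Big).$$
Hence
$$\psi(b,t)=\frac G{4\pi(1-\nu)}\big(|b|^2-\nu(b\cdot t)^2\big).$$

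**Twist.** Here $\alpha=\vartheta(e_1\otimes e_1+e_2\otimes e_2)+O(\vartheta^2)$. For $b\in a\mathbb Z^3$ we have $\psi(b,t)\ge\frac{Ga}{4\pi}\operatorname{tr}(b\otimes t)$, with equality for $(b,t)=(ae_i,e_i)$. This determines $g(\alpha)$ to leading order.

**Tilt.** Here $\alpha=-\vartheta\,n\otimes e_3+O(\vartheta^2)$. Straight edge dislocations with Burgers vectors $\pm ae_1,\pm ae_2$ give the upper bound for $g$. For the lower bound it suffices to prove
$$(|b_1|+|b_2|)\,|t_3|\le|b|^2-\tfrac12(b\cdot t)^2\qquad(b\in\mathbb Z^3,\ t\in S^2).$$

- If $b_3=0$, the right side is at least $|b|^2(1+t_3^2)/2\ge|b|^2|t_3|$.
- If $b_3\ne0$ and $b\ne(\pm1,\pm1,\pm1)$, then $|b_1|+|b_2|\le|b|^2/2$.
- In the remaining case, put $x=|t_3|$ and $y=\sqrt{1-x^2}$. We need $2x+\frac12(x+\sqrt2y)^2\le3$. This follows from $2x\le\frac56+\frac65x^2$ and $\frac7{15}x^2-\sqrt2xy+\frac76y^2\ge0$.

**The planar model.** A planar configuration extends to $(\operatorname{diag}(A,1),S\times\mathbb R)$. The tilt formula for $W=\operatorname{dist}^2(\cdot,SO(3))$, for which $G=1$ and $\nu=0$, then gives the lower bound.

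For the upper bound, use in §6 a network of distinct lines parallel to the rotation axis, with Burgers vectors $\pm ae_1,\pm ae_2$. Choose the cutoffs independent of the axial variable. All fields in the construction are then planar. ∎
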